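# Whitehead torsion and smooth $h$-cobordisms of four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer two questions about smooth five-dimensional $h$-cobordisms in the negative. First, not every Whitehead torsion is realised by a smooth $h$-cobordism: realisation fails for the product of the Poincaré sphere with an interval. Second, smoothly $h$-cobordant closed 4-manifolds need not be $s$-cobordant, or even simple homotopy equivalent. We construct arbitrarily large families of such manifolds with finite fundamental group, and an infinite family with infinite fundamental group.

## 1. Introduction

An $h$-cobordism on a manifold with boundary is always understood to be a product along the boundary. For a compact smooth manifold $M$ of dimension at least five, Whitehead torsion gives a bijection between the $h$-cobordisms on $M$ and $\mathrm{Wh}(\pi_1M)$. In dimension four, Donaldson showed that injectivity fails [D1]. The following two questions have remained open. They appear in Problem 4.18 of the K3 list [K3], and we use the formulation of Kupers–Powell [KP, Questions 1.1 and 1.2]. See also [KPR, Question 1.16].

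1. For a compact connected smooth 4-manifold $M$, is every element of $\mathrm{Wh}(\pi_1M)$ the torsion of a smooth $h$-cobordism on $M$?
2. Are smoothly $h$-cobordant compact 4-manifolds always smoothly $s$-cobordant?

### Previous results

Every torsion is realised topologically when the fundamental group is good, for example finite [KPR, Theorem 3.5]. Kupers and Powell [KP] answer both smooth questions positively in several cases, including oriented manifolds with finite cyclic fundamental group. They also show that the standard high-dimensional construction cannot realise certain torsions found by Rothaus [Ro]. This leaves open whether another construction can.

Nagy, Nicholson and Powell [NNP1] found infinitely many $h$-cobordant *topological* 4-manifolds with distinct simple homotopy types. The first *smooth* 4-manifolds that are homotopy equivalent but not simple homotopy equivalent come from Kasprowski–Nicholson–Veselá [KNV] and Hambleton–Ünlü [HU]. Kasprowski and Nicholson [KN] obtained such pairs with finite fundamental group. These smooth examples are distinguished by a stable diffeomorphism invariant with finitely many values. Since $h$-cobordant 4-manifolds are stably diffeomorphic, that method gives neither $h$-cobordant examples nor infinite families.

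### New results

Let $\Gamma\subset SU(2)$ be the binary icosahedral group, and let $\Sigma=S^3/\Gamma$.

**Theorem A.** *There is a surjective homomorphism $s\colon \mathrm{Wh}(\Gamma)\to\{\pm1\}$ whose kernel contains the torsion of every smooth $h$-cobordism on $\Sigma\times[0,1]$.*

**Theorem B.** *For every $m$ there are $m$ closed orientable smooth 4-manifolds with finite fundamental group that are all smoothly $h$-cobordant and pairwise not simple homotopy equivalent. They are doubles of finite 2-complexes that are themselves homotopy equivalent and pairwise not simple homotopy equivalent.*

**Theorem C.** *There are infinitely many closed orientable smooth 4-manifolds that are all smoothly $h$-cobordant and pairwise not simple homotopy equivalent.*

Theorem A answers Question 1, and each of Theorems B and C answers Question 2. The manifold in Theorem A has boundary, and we do not settle Question 1 restricted to closed manifolds.

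In Theorems B and C, equivalences need not preserve orientations or identifications of fundamental groups. The families in Theorem B cannot be made infinite: there are only finitely many homeomorphism types with given finite fundamental group and Euler characteristic [HK, Corollary 1.5].

The statement about 2-complexes also appears to be new. The examples of Metzler [Me] and Lustig [Lu] have infinite fundamental groups, and there are no examples with finite abelian fundamental group [La].

### Methods

The homomorphism $s$ is a determinant sign of the kind used by Rothaus. In Section 2 we show that it measures a change of orientation in an instanton moduli space. The orientation method is Donaldson's [D2], and the moduli space is the one that governs the trivial connection in instanton Floer theory [D3, Fr].

Sections 3–5 are independent of Section 2 and use no gauge theory. We use the doubles of Kreck and Schafer [KS], together with Lustig's idea of reducing torsion modulo the coordinates of $\pi_2$ [Lu]. Related doubling formulas appear in [NNP2] for high dimensions and in [HN] for homotopy types. Our presentations develop the relator-merging tricks of [HLM] and [Me].

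We write $[a,b]=aba^{-1}b^{-1}$ and ${}^ab=aba^{-1}$. The groups $K_1$ are written additively, and a bar denotes the involution given by conjugate transpose.

## 2. Failure of smooth realisation

### 2.1. The sign homomorphism

Let $\alpha\colon\Gamma\to SU(2)$ be the inclusion and $\theta$ the trivial homomorphism. For $\gamma\in\{\alpha,\theta\}$, let $V_\gamma$ be $\mathfrak g=\mathfrak{su}(2)$ with the adjoint action through $\gamma$. A matrix $A\in GL_k(\mathbb Z\Gamma)$ acts on $V_\gamma^k$, with real determinant $d_\gamma(A)$. Put
$$s[A]=\operatorname{sign}\bigl(d_\alpha(A)\,d_\theta(A)\bigr).$$
This equals $1$ on the units $\pm g$, so it defines a homomorphism on $\mathrm{Wh}(\Gamma)$.

**Lemma 2.1.** *The homomorphism $s$ is surjective.*

*Proof.* Let $z\in\Gamma$ be the central involution. The group $\Gamma/\langle z\rangle\subset SO(3)$ contains a dihedral group $D=\langle x,y\rangle$ of order ten, where $x$ is a rotation through $2\pi/5$. Put
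$$a=1+x-x^2,\qquad b=x-x^2-x^3+x^4,\qquad u=a+by.$$
Then
$$u(\bar a-by)=a\bar a-b\bar b=x+x^{-1}-1.$$
The right side is central and has inverse $x^2+x^{-2}-1$, so $u$ is a unit. Its augmentation is $1$. It acts as $1$ on the axis of $x$, and with determinant $2\cos(2\pi/5)-1<0$ on the perpendicular plane.

We lift an odd power of $u$ to $\mathbb Z\Gamma$. In $\mathbb F_2D\cong\mathbb F_2[C_2]\times M_2(\mathbb F_4)$, the first component of $u$ is $1$ and the second has trace $a+\bar a=1$. The second component therefore has distinct eigenvalues in $\mathbb F_{16}^\times$. Hence $u^{\pm15}=1+2v_\pm$ for some $v_\pm\in\mathbb ZD$.

Lift $v_\pm$ to $\tilde v_\pm\in\mathbb Z\Gamma$ and set $u_\pm=1+(1+z)\tilde v_\pm$. These elements are inverse to each other modulo $z-1$ and modulo $z+1$, hence in $\mathbb Z\Gamma$. Since $u_+$ maps to $u^{15}$, we have $s[u_+]=-1$. ∎

### 2.2. Gauge-theoretic setting

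We use the standard theory of $SU(2)$ instantons on manifolds with cylindrical ends modelled on homology spheres:

- Fredholm theory and linear gluing [D3, Chapter 3];
- compactness and gluing of instantons [D3, Chapter 4 and §5.1];
- orientability of the determinant line bundle [D2], [D3, §5.4];
- generic metrics and the description of charge-one instantons on $S^4$ [DK].

All flat connections on $\Sigma$ are nondegenerate, because $\Gamma$ is finite. We normalise energy so that the basic instanton on $S^4$ has energy $1$.

A non-flat finite-energy instanton on $\mathbb R\times\Sigma$ lifts to $\mathbb R\times S^3$ and extends over $S^4$. Its energy is therefore at least $1/120$. The instantons of energy one on $S^4$ are unobstructed and form an open 5-ball. The $\Gamma$-fixed set in this ball is the axis joining the poles, which is a single translation orbit. For each fixed instanton the action of $\Gamma$ lifts uniquely to the bundle, since $H_1(\Gamma)=H_2(\Gamma)=0$.

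The central instanton is the standard connection on a half-spin bundle, and $\Gamma$ acts on the fibres over the two poles by $\alpha$ and by $\theta$. Orienting $\Sigma$ appropriately, we obtain the following well-known fact.

> Up to translation there is exactly one instanton $B$ of energy $1/120$ on $\mathbb R\times\Sigma$. It runs from $\alpha$ to $\theta$ and is unobstructed.

A *homotopy cylinder* is a smooth oriented cobordism $X$ from $\Sigma$ to $\Sigma$ whose two boundary inclusions are homotopy equivalences and induce the same map on $\pi_1$ up to conjugacy. Let $Z$ be diffeomorphic to $X\#k(S^2\times S^2)$ for such an $X$ and some $k\ge0$. Let $Z^*$ be obtained by attaching cylindrical ends. The representations $\alpha,\theta$ give flat connections $\alpha_Z,\theta_Z$.

For a connection $A$, consider the operator
$$D_A=d_A^*\oplus d_A^+\colon\Omega^1\longrightarrow\Omega^0\oplus\Omega^+.$$
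We use Sobolev spaces with a small exponential weight that forces decay on the outgoing end and allows growth on the incoming end. With these weights, the operator of a flat connection on the cylinder is invertible. The operator $D_B$ is surjective, and its kernel is the line of translations, which we orient in the positive direction. The operator $D_{\gamma_Z}$ is injective, and its cokernel is
$$\mathcal H^+_\gamma(Z)\subset H^2(Z;V_\gamma),$$
the space of self-dual $L^2$ harmonic forms. The intersection form on $H^2(Z;V_\gamma)$ has signature $(3k,3k)$, and $\mathcal H^+_\gamma(Z)$ is a maximal positive subspace.

Let $\mathcal B_Z$ be the space of gauge equivalence classes of connections on $Z^*$ from $\alpha$ to $\theta$ with topological charge $1/120$. It is connected, and the line bundle $\det D$ over it is orientable. It contains two spliced connections:

- $B_\alpha$, obtained from $\alpha_Z$ by placing $B$ far along the outgoing end;
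- $B_\theta$, obtained from $\theta_Z$ by placing $B$ far along the incoming end.

In each case linear gluing gives an identification
$$\det D_{B_\gamma}\cong\ker D_B\otimes\bigl(\det\mathcal H_\gamma^+(Z)\bigr)^*.$$
An orientation of $\mathcal H^+_\gamma(Z)$ therefore orients $\det D$ over all of $\mathcal B_Z$. We say that orientations of $\mathcal H^+_\alpha(Z)$ and $\mathcal H^+_\theta(Z)$ **match** if they give the same orientation of $\det D$.

Matching is preserved as the metric varies continuously. It depends only on the smooth cobordism $Z$, and not on a connected sum decomposition.

### 2.3. Matching orientations

**Lemma 2.2.** *If $X$ is a homotopy cylinder, then the canonical orientations of the zero spaces $\mathcal H_\alpha^+(X)$ and $\mathcal H_\theta^+(X)$ match.*

*Proof.* Let $\mathcal M\subset\mathcal B_X$ be the moduli space of instantons. Its elements are non-flat. Their adjoint holonomy preserves no line, because $V_\alpha$ is irreducible. For a generic metric, $\mathcal M$ is therefore a regular 1-manifold, and $\det D$ is its tangent bundle.

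The energy is less than one, so no bubbling occurs. A divergent sequence in $\mathcal M$ has a subsequence converging to a broken instanton with a non-flat component on a cylinder. This component uses all the energy. It is therefore $B$, and the component on $X^*$ is flat. The flat component is $\alpha_X$ if the break is on the outgoing end, and $\theta_X$ if it is on the incoming end.

Both flat connections are isolated and unobstructed, so the gluing theorem gives exactly one end of $\mathcal M$ for each. In the second case the gluing parameter is cancelled by the stabiliser of $\theta_X$.

The two ends belong to the same arc of $\mathcal M$. Traverse it from the $B_\theta$ end to the $B_\alpha$ end. At the start $B$ moves in from $-\infty$, and at the finish it moves out to $+\infty$. At both ends, the tangent vector thus corresponds under gluing to a positive element of $\ker D_B$. ∎

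Now fix a decomposition $Z=X\#S$ with $S=\#^k(S^2\times S^2)$. Let $e=(e_1,\dots,e_k)$ be the spheres $S^2\times\mathrm{pt}$, with any orientations. Their Thom forms $\omega_i$ define a map
$$\mathfrak g^k\longrightarrow H^2(Z;V_\gamma),\qquad (v_i)\longmapsto\sum_i[\omega_i\otimes v_i].$$
Its image is a Lagrangian, so it projects isomorphically onto $\mathcal H^+_\gamma(Z)$. A fixed orientation of $\mathfrak g$ then gives an orientation $o_\gamma(e)$ of $\mathcal H_\gamma^+(Z)$. This does not depend on the flat trivialisations near the spheres, since those differ by elements of $SO(3)$.

**Lemma 2.3.** *The orientations $o_\alpha(e)$ and $o_\theta(e)$ match.*

*Proof.* Choose a path of connections $A_r$, $0\le r\le1$, on $X^*$ joining representatives of $B_\alpha$ and $B_\theta$. We can take each $A_r$ to be the product connection on the ball used for the connected sum. Extend it by the product connection over $S$, obtaining a path $A'_r$ on $Z^*$.

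Enlarge the domain of $D_{A'_r}$ by $\mathfrak g^k$, setting
$$\widehat D_r(a,(v_i))=D_{A'_r}a+\sum_i\omega_i^+\otimes v_i.$$
The orientation of $\mathfrak g^k$ identifies orientations of $\det\widehat D_r$ with those of $\det D_{A'_r}$, continuously in $r$.

The same enlargement makes $D_{\gamma_Z}$ invertible, because the image of $\omega_i^+\otimes v_i$ in its cokernel is the self-dual harmonic part of $[\omega_i\otimes v_i]$. Consequently $\widehat D_0$ and $\widehat D_1$ are surjective, and each has a one-dimensional kernel approximated by the cut-off translation vector of $B$. By definition, these vectors give the orientations determined by $o_\alpha(e)$ and $o_\theta(e)$. We must show that they agree under transport along $\widehat D_r$.

Stretch the $S^3$-neck of the connected sum. Use a small monotone exponential weight on it, allowing growth on the end of the punctured $S$. On the punctured $S$, the operator of the product connection is then injective with cokernel $H^+(S)\otimes\mathfrak g$. Its enlargement is therefore invertible, and it is independent of $r$.

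For a sufficiently long neck, linear gluing now identifies $\det\widehat D_r$, continuously in $r$, with the determinant line of $A_r$ on the punctured $X^*$. At $r=0,1$ the identification preserves the oriented kernels, since both are approximated by the same cut-off translation vector. The sign of the transport is therefore independent of $S$. For $S=S^4$ it is positive by Lemma 2.2. ∎

### 2.4. Proof of Theorem A

Let $W$ be a smooth $h$-cobordism from $X_0=\Sigma\times[0,1]$ to $X_1$. Both $X_i$ are homotopy cylinders. By handle trading, which is valid in dimension five, $W$ has a handle decomposition with only $k$ 2-handles and $k$ 3-handles. Let $Z$ be the middle level. Let $e$ be the belt spheres of the 2-handles and $e'$ the attaching spheres of the 3-handles. Their intersection matrix $A\in GL_k(\mathbb Z\Gamma)$ represents $\pm\tau(W,X_0)$.

Viewed from either end, the 2-handles are attached along null-homotopic circles, and $W$ is spin. Hence
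$$Z\cong X_0\#k(S^2\times S^2)\cong X_1\#k(S^2\times S^2),$$
with $e$ and $e'$ as the respective spheres $S^2\times\mathrm{pt}$. We claim that
$$o_\gamma(e')=\operatorname{sign}(d_\gamma(A))\,o_\gamma(e).\tag{2.1}$$

To see this, write $H^2(Z;V_\gamma)=\mathcal H^+\oplus\mathcal H^-$. The two Lagrangians are the graphs of isometries $f,f'\colon\mathcal H^+\to\mathcal H^-$ of Euclidean spaces. Their intersection pairing is
$$(v+fv)\cdot(w+f'w)=\langle v,(1-f^{-1}f')w\rangle.$$
This pairing is nonsingular, and $\det(1-O)\ge0$ for every orthogonal map $O$. So bases of the two Lagrangians project to the same orientation of $\mathcal H^+$ exactly when their intersection matrix has positive determinant. For the bases given by $e$ and $e'$, that determinant is $d_\gamma(A)$. This proves (2.1).

By Lemma 2.3, $o_\alpha(e)$ matches $o_\theta(e)$, and $o_\alpha(e')$ matches $o_\theta(e')$. Equation (2.1) then forces $d_\alpha(A)$ and $d_\theta(A)$ to have the same sign. Thus $s(\tau(W,X_0))=1$. Together with Lemma 2.1, this proves Theorem A. ∎

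**Corollary 2.4.** *There is a topological $h$-cobordism from $\Sigma$ to itself that has zero Kirby–Siebenmann invariant and no smooth structure.*

*Proof.* By topological realisation, there is a topological $h$-cobordism $W$ from $\Sigma\times[0,1]$ to some $X_1$ whose torsion has $s=-1$. Bordism invariance gives $\mathrm{ks}(X_1)=0$. If $X_1$ were smooth, the obstruction to extending the smooth structure on $\partial W$ over $W$ would lie in $H^4(W,\partial W;\mathbb Z/2)\cong H_1(\Gamma;\mathbb Z/2)=0$ [KiS]. Then $W$ would be smooth, contradicting Theorem A. ∎

## 3. A torsion invariant for doubles

For a finite presentation complex $K$, choose a spin 4-dimensional handlebody $X_K$ with one handle for each cell of $K$. Its double
$$M(K)=\partial(X_K\times I)$$
is a closed orientable smooth 4-manifold with fundamental group $\pi_1K$. The following fact is standard; compare [KS].

**Lemma 3.1.** *If $L\simeq K$, then $M(L)$ and $M(K)$ are smoothly $h$-cobordant.*

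*Proof.* The manifolds $X_L\times I$ and $X_K\times I$ are parallelisable. By immersion theory, a homotopy equivalence from the first to the second is homotopic to an immersion into the interior. General position makes this injective on the 2-dimensional spine. Shrinking towards the spine gives an embedding.

Let $W$ be the closure of its complement. The spines have codimension three, so both boundary inclusions of $W$ are isomorphisms on $\pi_1$. Excision gives $H_*(W,M(L);\mathbb Z[\pi_1K])=0$, and duality gives the same vanishing at the other end. ∎

Let $\mathcal O$ be $\mathbb F_5$ with the trivial involution, or $\mathbb Z[e^{\pi i/3}]$ with complex conjugation. For a group $Q$, put
$$R=\mathcal O[Q],\qquad \mathrm{Wh}(Q;\mathcal O)=K_1(R)/\langle\mathcal O^\times,Q\rangle.$$
Since $\mathcal O$ is Euclidean, every invertible matrix over $\mathcal O$ represents zero in this group.

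Fix a group $G$ and an involution-preserving ring homomorphism $\rho\colon\mathbb ZG\to R$ with $\rho(G)\subset\mathcal O^\times Q$. We consider finite presentation complexes $K$ with a given identification $\pi_1K=G$. Write $C(K)$ for the cellular chain complex of the universal cover.

Call $K$ **tight** if the map
$$\pi_2K=\ker d_2\longrightarrow R\otimes_{\mathbb ZG}C_2(K)$$
is zero. By the Hopf exact sequence, this holds exactly when the surjection $H_2(K;R)\to H_2(G;R)$ is injective. Tightness is therefore preserved by homotopy equivalences that induce the identity on $G$.

**Proposition 3.2.** *Let $K$ and $L$ be tight. Suppose that $\phi\in\operatorname{Aut}(G)$ satisfies $\rho\phi=\sigma\rho$ for some $\sigma\in\operatorname{Aut}(Q)$.*

1. *Every map $L\to K$ inducing $\phi$ gives a $\sigma$-semilinear chain equivalence $R\otimes C(L)\to R\otimes C(K)$. Its torsion $\delta=\delta(L,K;\phi)\in\mathrm{Wh}(Q;\mathcal O)$ is independent of the map.*
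2. *Every homotopy equivalence $F\colon M(L)\to M(K)$ inducing $\phi$ satisfies $\rho_*\tau(F)=\delta-\bar\delta$.*

*Proof.* Changing the identification of $\pi_1L$ by $\phi$ preserves tightness, so we may assume $\phi=\mathrm{id}$. Put $C=C(K)$ and $C'=C(L)$.

(1) Both complexes have $H_0=\mathbb Z$ and $H_1=0$. Hence there are chain maps in both directions inducing the identity on $H_0$. Two such maps $C'\to C$ differ by a null-homotopic map plus a map $C'_2\to\ker d_2$. The latter vanishes over $R$. The same argument applies to the composites $C\to C$ and $C'\to C'$, which proves (1).

(2) The double has the handles of $X_K$ together with their duals. This gives a based exact sequence
$$0\to C\to C(M(K))\to C^{4-*}\to0.$$
The fold map $M(K)\to X_K$ splits it. Thus $C(M(K))$ is simply isomorphic to $C\oplus C^{4-*}$, and likewise for $L$. Write the chain map of $F$ as
$$\begin{pmatrix}f&b\\c&h\end{pmatrix}\colon C'\oplus(C')^{4-*}\longrightarrow C\oplus C^{4-*}.$$

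The chain map $b$ can be nonzero only in degree two. Its source is zero in degree one, so its image lies in $\ker d_2$. Hence $b$ vanishes over $R$, and the matrix becomes triangular.

The map $f$ induces the identity on $H_0$, so it has torsion $\delta$ over $R$. The map $h$ is dual to a chain map $g\colon C\to C'$. On $H_0$, the map $g$ is the isomorphism induced by $F$ on $H^4(-;\mathbb ZG)=\mathbb Z$, so it is $\pm1$. By the proof of (1), $\pm g$ is a homotopy inverse of $f$ over $R$. Therefore $g$ has torsion $-\delta$, and $h$ has torsion $-\bar\delta$. Adding the two diagonal terms proves (2). ∎

**Corollary 3.3.** *Let $K$ be tight. For $i=1,2$, let $f_i\colon K_i\to K$ be a homotopy equivalence inducing the identity on $G$, and put $\xi_i=\rho_*\tau(f_i)$. Suppose that $\rho\phi=\sigma\rho$ and $\delta(K,K;\phi)=0$.*

1. *If a simple homotopy equivalence $K_1\to K_2$ induces $\phi$, then $\sigma_*\xi_1=\xi_2$.*
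2. *If a simple homotopy equivalence $M(K_1)\to M(K_2)$ induces $\phi$, then $\sigma_*(\xi_1-\bar\xi_1)=\xi_2-\bar\xi_2$.*

*Proof.* The composition formula for torsion gives $\delta(K_1,K_2;\phi)=\sigma_*\xi_1-\xi_2$. Apply Proposition 3.2. ∎

We will construct the maps $f_i$ by **changing relators**. Suppose that two presentations on the same generators define $G$, and that each new relator is written as a product of conjugates of old relators and their inverses. Recording the conjugating elements and exponents gives a matrix over $\mathbb ZG$. The identity of the 1-skeleton extends to a map from the new complex to the old one that induces this matrix on $C_2$. If the matrix is invertible, the map is a homotopy equivalence, and its torsion is the class of the matrix.

## 4. Finite fundamental groups

### 4.1. The torsions

Write $\mathbb Z_5$ for the 5-adic integers. For a finite 5-group $P$, we use the following results from Oliver's book [Ol].

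- The map $SK_1(\mathbb ZP)\to SK_1(\mathbb Z_5P)$ is surjective (Chapter 3).
- There is an isomorphism $SK_1(\mathbb Z_5P)\cong H_2(P)/H_2^{\mathrm{ab}}(P)$, where $H_2^{\mathrm{ab}}(P)$ is generated by the classes of commuting pairs. The involution acts on this group as $-1$ (Theorem 8.6).
- The kernel of $K_1(\mathbb Z_5P)\to K_1(\mathbb F_5P)$ is torsion-free. Indeed, it is the image of $K_1(\mathbb Z_5P,(5))$. The logarithm identifies that relative group with a free $\mathbb Z_5$-module on the conjugacy classes of $P$, compatibly with the rational logarithm on $K_1(\mathbb Z_5P)$ (Theorem 2.8).

**Lemma 4.1.** *For every $m\geq1$ there are a finite 5-group $P$ and a class in $K_1(\mathbb ZP)$ whose image $\xi\in\mathrm{Wh}(P;\mathbb F_5)$ has order $5^m$ and satisfies $\bar\xi=-\xi$.*

*Proof.* We first show that $SK_1(\mathbb Z_5P)\to\mathrm{Wh}(P;\mathbb F_5)$ is injective. Let $x$ be in its kernel. For some $g\in P$ and some fourth root of unity $\lambda\in\mathbb Z_5$, the torsion element $x-[\lambda g]$ vanishes modulo $5$. Hence $x=[\lambda g]$. Taking determinants in $\mathbb Z_5[P^{\mathrm{ab}}]$ gives $\lambda=1$ and $g\in[P,P]$, so $x=0$.

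It remains to find $P$ such that $H_2(P)/H_2^{\mathrm{ab}}(P)$ has an element of order $5^m$. We use a group of the kind considered in [Ol, Chapter 8]. Put $\Omega=(\mathbb Z/5^{2m})^4$ and $w_0=e_1\wedge e_2+e_3\wedge e_4$. Let $P=\Omega\times(\Lambda^2\Omega/\langle w_0\rangle)$, with product
$$(v,w)(v',w')=(v+v',\,w+w'+\tfrac12v\wedge v').\tag{4.1}$$
By the five-term exact sequence, the image of $H_2(P)$ in $H_2(\Omega)=\Lambda^2\Omega$ is $\langle w_0\rangle\cong\mathbb Z/5^{2m}$. A commuting pair maps to an element $v\wedge v'=jw_0$. Taking exterior squares gives $2j^2\equiv0\pmod{5^{2m}}$, so $5^m$ divides $j$. Thus $H_2(P)/H_2^{\mathrm{ab}}(P)$ surjects onto $\mathbb Z/5^m$. ∎

### 4.2. The group and its presentations

Fix a finite 5-group $P=\langle x_1,\dots,x_d\mid r_1,\dots,r_e\rangle$. Let $n=4\ell$, where $\ell$ is any prime with $\ell^2\ge8\ell+1+e$.

Let $V=\mathbb F_5^{2n}$, with symplectic form $\omega$ and ordered symplectic basis
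$$Y=\{a_1<\dots<a_n<b_1<\dots<b_n\}.$$
Let $E=V\times\mathbb F_5$ be the Heisenberg group, with product
$$(v,z)(v',z')=(v+v',\,z+z'+\tfrac12\omega(v,v')).$$
Put
$$N=\prod_{g\in P}E_g,\qquad G=N\rtimes(P\times\langle t\rangle).$$
Here $P$ permutes the copies $E_g$ of $E$ by translation. The element $t$ has order four and acts on every copy by $(v,z)\mapsto(2v,4z)$. We identify $y\in Y$ with $(y,0)\in E_1$.

Take $R=\mathbb F_5P$, and define $\rho$ by
$$\rho(N)=1,\qquad\rho|_P=\mathrm{id},\qquad\rho(t)=-1.$$

To obtain a tight presentation, we impose the relations in the list
$$\mathcal E=\{y^5\ (y\in Y),\ t^4,\ r_1,\dots,r_e\}$$
without giving them 2-cells of their own. For each $r\in\mathcal E$, choose a four-element subset $S_r\subset\{a_1,\dots,a_n\}$, so that any two of these subsets share at most one element. This is possible: identify the $a_i$ with $\{0,1,2,3\}\times\mathbb F_\ell$ and use the $\ell^2$ graphs of affine functions.

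Choose a word in the $x_i$ for each element of $P$. Let $P_+$ contain one element from each pair $\{g,g^{-1}\}$ with $g\ne1$. Let $K$ be the presentation complex with generators $x_i$, $t$ and $Y$, and the following relators.

- **(R1)** $[t,x_i]$ for all $i$, and $tyt^{-1}y^{-2}$ for $y\in Y$.
- **(R2)** $[y,{}^gy']$ for $y,y'\in Y$ and $g\in P_+$.
- **(R3)** $[y,y']$ for $y<y'$ with $(y,y')$ not of the form $(a_i,b_i)$, modified as follows. For each $S_r=\{y_1<y_2<y_3<y_4\}$, replace $[y_1,y_2]$ and $[y_3,y_4]$ by $[y_1,y_2]r^{-1}$ and $[y_3,y_4]r^{-1}$.
- **(R4)** $s_i=[a_i,b_i][a_n,b_n]^{-1}$ for $1\le i<n$.

For $A\in GL_{n-1}(\mathbb ZP)$, write $A_{ij}=\sum_gA_{ij}(g)g$. Let $K_A$ be obtained from $K$ by replacing (R4) with
$$s_i^A=\prod_{j,g}({}^gs_j)^{A_{ij}(g)},\tag{4.2}$$
where the factors are taken in any order.

**Lemma 4.2.** *Both $K$ and $K_A$ have fundamental group $G$. There is a homotopy equivalence $K_A\to K$ that induces the identity on $G$ and has torsion $[A]$.*

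*Proof.* Work first in the group $G'$ defined by (R1)–(R3). For $r\in\mathcal E$ we have $r=[y_1,y_2]=[y_3,y_4]$. The other four commutators within $S_r$ are unmodified, so $r$ commutes with $y_1$ and $y_2$. Therefore
$${}^tr=[y_1^2,y_2^2]=r^4,\qquad r^5=[y_1^5,y_2].$$
If $r=y^5$, then also ${}^tr=r^2$. Thus $r^2=1$, so ${}^tr=1$ and $r=1$. Every other $r\in\mathcal E$ commutes with $t$, so $r^3=1$. Since $y_1^5=1$, it also satisfies $r^5=1$. Hence all the words in $\mathcal E$ are trivial in $G'$.

Now impose (R4). The common value of the $[a_i,b_i]$ commutes with every $y\in Y$, because $y$ commutes with some pair $a_i,b_i$. So $Y$ generates a quotient of $E$. This subgroup is normalised by $t$, and its conjugates by distinct elements of $P$ commute. The presented group thus has order at most $|G|$. It surjects onto $G$, so it is $G$.

In $G'$, the elements ${}^g[a_i,b_i]$ all commute with each other. The $P$-conjugates of the $s_i$ therefore generate an abelian subgroup, which is a $\mathbb ZP$-module. Since $A$ is invertible, the $s_i^A$ generate the same module. Thus $\pi_1K_A=G$, and changing relators gives the required equivalence. ∎

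### 4.3. Tightness and automorphisms

Let $U=N^{\mathrm{ab}}=\bigoplus_{g\in P}V_g$. The element $t$ acts on $\Lambda^2U$ as $4=-1$, so $G$ acts on $\Lambda^2U$ through $\rho$. Since $|P|$ is odd,
$$\Lambda^2U=(R\otimes_{\mathbb F_5}\Lambda^2V_1)\oplus\bigoplus_{g\in P_+}R\otimes_{\mathbb F_5}(V_1\wedge V_g).\tag{4.3}$$
Let $H$ be the free submodule obtained by replacing $\Lambda^2V_1$ with $\ker(\omega\colon\Lambda^2V_1\to\mathbb F_5)$. It has an $R$-basis consisting of the elements
$$y\wedge gy',\qquad y\wedge y',\qquad a_i\wedge b_i-a_n\wedge b_n,\tag{4.4}$$
indexed by the relators (R2), (R3) and (R4), respectively.

Give $\widetilde U=U\times\Lambda^2U$ the product (4.1). The extension
$$1\to\Lambda^2U\to\widetilde U\rtimes(P\times\langle t\rangle)\to U\rtimes(P\times\langle t\rangle)\to1\tag{4.5}$$
pulls back to a class $\eta\in H^2(G;\Lambda^2U)$. Evaluation gives an $R$-linear map $\eta_*\colon H_2(G;R)\to\Lambda^2U$.

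**Lemma 4.3.** *The complex $K$ is tight, and $\eta_*$ identifies $H_2(K;R)$ with $H$. This identification is induced by a chain equivalence from $R\otimes C(K)$ to $H$, placed in degree two and based by (4.4), with zero torsion in $\mathrm{Wh}(P;\mathbb F_5)$.*

*Proof.* Let $K^\circ$ consist of the 1-skeleton and the cells (R1). Over $R$, the edge $t$ has boundary $-2$ times the vertex. Modulo that edge, the cell $[t,x_i]$ has boundary $-2$ times the edge $x_i$, and the cell $tyt^{-1}y^{-2}$ has boundary $-3$ times the edge $y$. Hence $R\otimes C(K^\circ)$ is contractible with zero torsion. It follows that
$$R\otimes C(K)\longrightarrow R\otimes C(K,K^\circ)$$
is a chain equivalence with zero torsion. Its target lies in degree two and is based by (R2)–(R4).

A cocycle on $K$ representing $\eta$ is obtained by evaluating each relator on the lifts $x_i$, $t$, $(y,0)$ in the middle group of (4.5). The relators (R1) and the words in $\mathcal E$ evaluate trivially. The relators (R2)–(R4) evaluate to the elements (4.4). This cocycle thus gives a based isomorphism $R\otimes C_2(K,K^\circ)\cong H$.

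In particular, the composite $H_2(K;R)\to H_2(G;R)\to\Lambda^2U$ is injective, so $K$ is tight. ∎

**Lemma 4.4.** *After composition with an inner automorphism, every $\phi\in\operatorname{Aut}(G)$ satisfies $\rho\phi=\sigma\rho$ for some $\sigma\in\operatorname{Aut}(P)$, and $\delta(K,K;\phi)=0$.*

*Proof.* By Sylow's theorem, we may assume that $\phi$ preserves $\langle t\rangle$. It then preserves $N=[G,\langle t\rangle]$ and the centraliser $C_G(t)=P\times\langle t\rangle$. Hence it preserves $P$. Since $t$ and $t^{-1}$ act on $U$ by different scalars, $\phi(t)=t$. Thus $\rho\phi=\sigma\rho$ with $\sigma=\phi|_P$.

Consider the commutator pairing $U\times U\to[N,N]=\mathbb F_5^P$. The rank of $[u,-]$ is the number of nonzero components of $u$. So $\phi$ preserves $\bigcup_gV_g$. A linear subspace of this union lies in a single $V_g$, and therefore $\phi$ permutes the $V_g$. After conjugating by an element of $P$, we may assume $\phi(V_1)=V_1$. Then $\phi(V_g)=V_{\sigma(g)}$.

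The induced map $\phi_U$ lifts to $\widetilde U$ as $\phi_U\times\Lambda^2\phi_U$, giving an automorphism of the extension (4.5). By naturality, $\phi$ acts on $H_2(K;R)=H$ as $\Lambda^2\phi_U$.

This map preserves $\ker\omega\subset\Lambda^2V_1$, and it sends $V_1\wedge V_g$ to
$$V_1\wedge V_{\sigma(g)}=\sigma(g)\cdot(V_1\wedge V_{\sigma(g)^{-1}}).$$
One of $\sigma(g)^{\pm1}$ lies in $P_+$. In the basis (4.4), the matrix therefore permutes the blocks of (4.3), and each nonzero block is an element of $P$ times an invertible matrix over $\mathbb F_5$. Its class in $\mathrm{Wh}(P;\mathbb F_5)$ is zero. By Lemma 4.3, this class is $\delta(K,K;\phi)$. ∎

### 4.4. Proof of Theorem B

Take $P$ and $\xi$ from Lemma 4.1. Choose $\ell$ large enough that $\xi$ is represented by some $A\in GL_{n-1}(\mathbb ZP)$. For $1\le j\le m$, put $K_j=K_{A^{5^j}}$ and $\xi_j=5^j\xi$.

By Lemmas 4.2 and 3.1, the $K_j$ are homotopy equivalent and the $M(K_j)$ are smoothly $h$-cobordant. Both $\xi_j$ and $\xi_j-\bar\xi_j=2\xi_j$ have order $5^{m-j}$.

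Suppose there is a simple homotopy equivalence $K_i\to K_j$ or $M(K_i)\to M(K_j)$. Moving the base point changes its induced automorphism by an arbitrary inner automorphism, so we may assume the conclusion of Lemma 4.4. Corollary 3.3 then shows that $5^{m-i}=5^{m-j}$. Hence $i=j$. ∎

## 5. An infinite family

In this section we put
$$\zeta=e^{\pi i/3},\qquad\mathcal O=\mathbb Z[\zeta],\qquad Q=C_9\times\mathbb Z=\langle c\rangle\times\langle q\rangle,\qquad R=\mathcal O[Q].$$
Note that $1-\zeta+\zeta^2=0$, and that $\zeta-1$ is a unit.

### 5.1. The torsions

Recall that $NK_1(S)$ is the kernel of the map $K_1(S[v])\to K_1(S)$ given by $v\mapsto0$. The group $NK_1(\mathbb ZC_9)$ is nonzero by a theorem of Martin (see [Ni, §1.2]), and it is 3-primary torsion [We]. Choose $A(v)\in GL_k(\mathbb ZC_9[v])$ representing a nonzero element $x$ of this group. For $j\geq1$, put
$$\xi_j=[A(q^j)]\in\mathrm{Wh}(Q;\mathcal O).$$

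**Lemma 5.1.** *The set $\{\xi_j-\bar\xi_j:j\ge1\}$ is infinite.*

*Proof.* We use Farrell's argument [Fa]. Put $x_j=[A(v^j)]\in NK_1(\mathbb ZC_9)$. The transfer $F_j$ along $v\mapsto v^j$ satisfies $F_jx_j=jx$. On the other hand, each fixed element of $NK_1$ is killed by $F_j$ for all large $j$. Since $jx\ne0$ whenever $3\nmid j$, there are infinitely many distinct $x_j$.

They remain distinct in $NK_1(\mathcal OC_9)$, because extension followed by restriction of scalars is multiplication by two.

The Bass–Heller–Swan decomposition of $K_1(\mathcal OC_9[q^{\pm1}])$ has two summands $NK_1(\mathcal OC_9)$, one for positive and one for negative powers of $q$ [Ba, Chapter XII]. Projection to the positive summand kills $\mathcal O^\times$, $Q$ and $\bar\xi_j$. It therefore sends $\xi_j-\bar\xi_j$ to $x_j$. ∎

### 5.2. The group

Let $T=\langle t,y\mid y_1=y_0y_2\rangle$, where $y_i=t^iyt^{-i}$. This is the trefoil group, and the presentation is aspherical. Let $F_2$ be free on $z_1,z_2$. For an integer $\nu\ge4$, to be fixed in §5.3, put
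$$G_1=Q\times\langle t\rangle,\qquad G_2=T\times F_2,\qquad G_3=\mathbb Z^\nu,$$
$$G=(G_1*_{\langle t\rangle}G_2)*G_3.$$
Here $t$ has infinite order. Define $\rho$ to be the identity on $Q$, to send $t$ to $\zeta$, and to send $y$, $F_2$ and $G_3$ to $1$.

Let $K$ have generators $c,q,t,y,z_1,z_2,d_1,\dots,d_\nu$. Its relators are the commutators $[d_i,d_l]$ for $i<l$, together with
$$[t,c],\quad[t,q],\quad[t,z_1],\quad[t,z_2],\quad y_0y_2y_1^{-1},\quad[y,z_1]c^{-9},\quad[y,z_2][c,q]^{-1}.\tag{5.1}$$

**Lemma 5.2.** *The complex $K$ has fundamental group $G$ and is tight.*

*Proof.* Let $(z,r)$ be $(z_1,c^9)$ or $(z_2,[c,q])$. The relators (5.1) say that $[y,z]=r$, and they imply that $t$ commutes with $z$ and $r$. Thus $[y_i,z]=r$ for all $i$. Consequently
$$r=[y_1,z]=[y_0y_2,z]={}^{y_0}[y_2,z]\,[y_0,z]={}^{y_0}r\cdot r,$$
so $r=1$. It follows that $\pi_1K=G$.

We next compute homology with coefficients twisted by $\rho$. The Fox derivative of the trefoil relator with respect to $t$ maps to zero, and the derivative with respect to $y$ maps to $1-\zeta+\zeta^2=0$. Hence the homology of $T$ with coefficients in $\mathcal O$ is $0,\mathcal O,\mathcal O$ in degrees $0,1,2$. By the Künneth theorem, the corresponding groups for $G_2$ are $0,\mathcal O,\mathcal O^3$.

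The groups $\langle t\rangle$ and $G_1$ are $R$-acyclic, because $\zeta-1$ is a unit. Mayer–Vietoris now gives $H_0(G;R)=0$ and
$$H_i(G;R)=R\otimes_{\mathcal O}\bigl(H_i(G_2;\mathcal O)\oplus H_i(G_3;\mathcal O)\bigr)\qquad(i=1,2).\tag{5.2}$$
These modules are free, of ranks $1+\nu$ and $3+\binom\nu2$.

The homology of $K$ agrees with that of $G$ in degrees zero and one. In particular it is free in those degrees, so $R\otimes C(K)$ splits. Since $\chi(K)=2-\nu+\binom\nu2$, the module $H_2(K;R)$ is stably free of rank $3+\binom\nu2$. The ring $R$ is commutative, so the surjection $H_2(K;R)\to H_2(G;R)$ is an isomorphism. ∎

**Lemma 5.3.** *The subgroup $\operatorname{Aut}_\rho(G)=\{\phi:\rho\phi=\rho\}$ has finite index in $\operatorname{Aut}(G)$. Every element of it satisfies $\delta(K,K;\phi)=0$.*

*Proof.* The group $G$ acts on its Bass–Serre tree with cyclic edge stabilisers. The centraliser of a hyperbolic element translates its axis, so this centraliser is an extension of $\mathbb Z$ by a cyclic group.

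Let $\phi$ be any automorphism of $G$. Every element of $\phi(T)$, $\phi(F_2)$ or $\phi(G_3)$ centralises either a non-abelian free group or a copy of $\mathbb Z^4$. It is therefore elliptic. These three subgroups are finitely generated, so each fixes a vertex. The first two commute, so they fix a common vertex.

Among the vertex groups, only $G_2$ is non-abelian. Only $G_3$ contains $\mathbb Z^4$, since $G_1$ has rank two and $G_2$ has cohomological dimension three. Thus $\phi$ maps each of $G_2$ and $G_3$ into a conjugate of itself.

It follows that $\phi$ descends to $G/\langle\!\langle G_2,G_3\rangle\!\rangle=Q$. It therefore preserves the $\mathbb Z$-component of
$$\rho\colon G\longrightarrow\langle\zeta\rangle\times C_9\times\mathbb Z$$
up to sign. There are only finitely many homomorphisms from $G$ to the other two factors. So the orbit of $\rho$ is finite, which proves the first assertion.

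Now let $\phi\in\operatorname{Aut}_\rho(G)$. For $i=2,3$, write $\phi|_{G_i}$ as an endomorphism of $G_i$ followed by conjugation by an element $g_i$. This endomorphism preserves $\rho$. Hence $\phi$ preserves each summand in (5.2), and acts on it by $\rho(g_i)^{\pm1}$ times a matrix over $\mathcal O$. This matrix is invertible over $R$, and hence over $\mathcal O$ by augmentation. All these maps represent zero in $\mathrm{Wh}(Q;\mathcal O)$.

Finally, $R\otimes C(K)$ has free homology. The torsion of a self-equivalence is therefore the alternating sum of its classes on homology. Thus $\delta(K,K;\phi)=0$. ∎

### 5.3. Realising all the torsions on one complex

**Lemma 5.4.** *There is a value of $\nu$ such that, for every $j\ge1$, there are a finite presentation complex $K_j$ and a homotopy equivalence $K_j\to K$ that induces the identity on $G$ and has torsion $[A(q^j)]$.*

*Proof.* Choose a finite set $\mathcal F$ of monomials $c^av^b$ with the following property. It contains $1$, every monomial occurring in $A(v)$, and every product of a monomial of $A(v)^{-1}$ with a monomial of $A(v)$. Put
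$$J=\mathcal F\times\{1,\dots,k\},\qquad\nu=2k+4|J|^2.$$
These choices do not depend on $j$.

Let $s_i=[d_{2i-1},d_{2i}]$ for $1\le i\le k$. Divide the remaining generators of $G_3$ into disjoint quadruples indexed by $J\times J$. Given $j$, interpret each monomial as a word in $c,q$ by putting $v=q^j$. For $\iota=(g,i)\in J$, put $w_\iota={}^gs_i$.

Obtain $K_j$ from $K$ by two changes:

- Replace each $s_i$ by the word $s_i^A$ given by formula (4.2).
- For the quadruple $d,d',d'',d'''$ indexed by $(\iota,\iota')$, replace $[d,d']$ and $[d'',d''']$ by $[d,d']w_\iota^{-1}$ and $[d'',d''']w_{\iota'}^{-1}$.

The new relators are products of conjugates of the old ones. We check that they also imply the old ones. The relators (5.1) are unchanged, so $c^9=[c,q]=1$ in $\pi_1K_j$. In each quadruple, $d$ and $d'$ still commute with $d''$ and $d'''$. Hence all the $w_\iota$ commute with each other. Writing $A'=A(v)^{-1}$, we obtain
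$$s_i=\prod_{l,g}({}^gs_l^A)^{A'_{il}(g)}=1.$$
Indeed, every conjugate of an $s_l$ that occurs on expanding this product is one of the commuting elements $w_\iota$. All the old relators follow, so $\pi_1K_j=G$.

The matrix of this change of relators is block triangular, with diagonal blocks $A(q^j)$ and an identity matrix. This gives the required equivalence. ∎

### 5.4. Proof of Theorem C

By Lemma 5.1, we can choose an infinite set of indices $j$ for which the elements $\xi_j-\bar\xi_j$ are distinct. The corresponding manifolds $M_j=M(K_j)$ are smoothly $h$-cobordant, by Lemmas 5.4 and 3.1.

Suppose that infinitely many of them admit simple homotopy equivalences $F_j\colon M_j\to M_{j_0}$. By Lemma 5.3, two of the induced automorphisms lie in the same left coset of $\operatorname{Aut}_\rho(G)$. Thus, for some $i\ne j$, the simple homotopy equivalence $F_j^{-1}F_i\colon M_i\to M_j$ induces an element of $\operatorname{Aut}_\rho(G)$. Lemma 5.3 and Corollary 3.3 then give
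$$\xi_i-\bar\xi_i=\xi_j-\bar\xi_j,$$
which is a contradiction.

Each simple homotopy type therefore contains only finitely many of the $M_j$, and infinitely many types occur. ∎
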